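\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\CL}{CL}
\DeclareMathOperator{\BCL}{BCL}
\DeclareMathOperator{\NRD}{NRD}
\DeclareMathOperator{\SP}{SP}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\clip}{clip}

\begin{document}

\title{Optimal Sparsification of CSPs of Any Arity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Butti and \v{Z}ivn\'y determined which binary CSPs on $n$ variables have
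$\eps$-sparsifiers with $O(\eps^{-2}n)$ constraints. For higher arities,
Brakensiek and Guruswami showed that the size of a sparsifier is governed by the
chain length $\CL$, up to polylogarithmic factors. We remove these factors:
every weighted CSP instance, and every weighted set system, has an
$\eps$-sparsifier of size $O(\eps^{-2}\CL)$. Hence a predicate of any arity on
any finite domain has linear-size sparsifiers exactly when its chain length is
linear, and every hypergraph has a cut sparsifier with $O(\eps^{-2}n)$
hyperedges. We also find the optimal bound for unweighted set systems in terms
of non-redundancy, and extend the classification to valued predicates.
\end{abstract}

\section{Introduction}

Bencz\'ur and Karger~\cite{BK} proved that all cuts of a weighted graph on $n$
vertices can be approximated within a factor of $1\pm\eps$ by a re-weighted
subgraph with $O(\eps^{-2}n\log n)$ edges. Batson, Spielman, and
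Srivastava~\cite{BSS} removed the logarithm, and their bound is
optimal~\cite{ACK,CKST}. The edges in a cut are the satisfied constraints of a
particular constraint satisfaction problem (CSP), so the same question can be
asked of every CSP.

Let $D$ be a finite set and $P:D^k\to\{0,1\}$ a predicate. An instance
$I=(V,D,\Pi,w)$ of $\CSP(P)$ consists of a set $V$ of $n$ variables, a set $\Pi$
of \emph{constraints}, each a $k$-tuple of distinct variables, and positive
weights $w$ on $\Pi$. An assignment $A:V\to D$ \emph{satisfies} $\pi$ if
$P(A(\pi))=1$, and its value is
\[
  \Val_I(A)=\sum_{\pi\in\Pi}w(\pi)P(A(\pi)).
\]
For $0<\eps<1$, an \emph{$\eps$-sparsifier} of $I$ is a re-weighted subinstance
$I'$ with $\Val_{I'}(A)\in(1\pm\eps)\Val_I(A)$ for all $A$. Let $\SP_P(n,\eps)$
be the least $s$ such that every $n$-variable instance of $\CSP(P)$ has an
$\eps$-sparsifier with at most $s$ constraints. We call $P$ \emph{sparsifiable}
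if $\SP_P(n,\eps)=O(\eps^{-2}n)$.

Filtser and Krauthgamer~\cite{FK} found the sparsifiable predicates with
$k=|D|=2$. Butti and \v{Z}ivn\'y~\cite{BZ} did so for $k=2$ and every finite
$D$, and left higher arities open. Khanna, Putterman, and
Sudan~\cite{KPS24,KPS25} then obtained near-linear sparsifiers for linear codes,
and thereby for predicates defined by equations over Abelian groups.

The general picture involves a parameter from~\cite{LW,BCK}. A \emph{chain} in
$I$ is a sequence of constraints $\pi_1,\dots,\pi_\ell$ such that, for each $j$,
some assignment satisfies $\pi_j$ and none of $\pi_{j+1},\dots,\pi_\ell$. The
\emph{chain length} $\CL(I)$ is the length of a longest chain, and $\CL_P(n)$ is
its maximum over $n$-variable instances of $\CSP(P)$. (Much of the literature
attaches this parameter to the negation of $P$.) Brakensiek and
Guruswami~\cite{BG} proved that $\SP_P(n,\eps)\geq\CL_P(n)$, and that an instance
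with $m$ constraints has a sparsifier of size $O(\eps^{-2}\CL(I)\log^6m)$.
Brakensiek, Guruswami, and Putterman~\cite{BGP} replaced $\log^6m$ by a factor
polylogarithmic in $\CL(I)/\eps$. These bounds cannot tell linear size from
near-linear size, so they do not decide sparsifiability.

Bounds without logarithms have recently been found in linear-algebraic settings.
Reis and Rothvoss~\cite{RR26} obtained them for subspaces of $\ell_1$, and Dai
and Kosov~\cite{DK} for subspaces of $\ell_p$ with $1<p<2$. Closest to our work,
Basu, Kothari, Meka, and Tudose~\cite{BKMT} sparsified Cayley graphs of a finite
Abelian group $G$ to $O(\eps^{-2}\log|G|)$ generators. This gives linear size
for binary linear codes, and so for the parity predicates singled out
in~\cite{BZ}. Their proof relies on the symmetry of the characters of $G$, which
has no counterpart for a general predicate.

\paragraph{Contributions}
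Our main result, Theorem~\ref{thm:main}, is that every instance $I$ has an
$\eps$-sparsifier with $O(\eps^{-2}\CL(I))$ constraints. The constant is
absolute: it does not depend on the predicate, the arity, the domain, or the
weights. Thus $\SP_P(n,\eps)=\Theta(\CL_P(n))$ for every fixed $\eps$, and
\[
  P\text{ is sparsifiable}\iff\CL_P(n)=O(n).
\]
The dependence on $\eps$ is optimal for every sparsifiable predicate that
depends on at least two arguments. The upper bound holds for arbitrary set
systems. It gives linear-size sparsifiers for cuts in hypergraphs with edges of
any size, for matroid quotients, and for linear codes over any field
(Section~\ref{sec:examples}).

The appendix has two further tight results. For unweighted set systems on $m$
points with non-redundancy $d$, the optimal size is
$\Theta(\eps^{-2}d\log(2+\eps^2m/d))$, provided $d$ is at least a constant times
$\log(1/\eps)$ (Section~\ref{sec:unweighted}). This improves both the upper and
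the lower bound of Lovett, Meka, and Wang~\cite{LMW}, and confirms the
dependence on $\eps$ that they expected. For predicates with arbitrary
non-negative values, we determine the size of sparsifiers up to a constant
factor for each small fixed $\eps$, and give an explicit dichotomy in the binary
case (Section~\ref{sec:valued}).

As in~\cite{RR20,RR26,BKMT}, we repeatedly delete a constant fraction of the
constraints using a partial colouring. We find the colouring by optimising a
random linear function, an idea of Eldan and Singh~\cite{ES}. In place of the
volume estimates of~\cite{RR26,BKMT}, we use duality to show that the step can
fail only if truncated non-negative combinations of the sets correlate well with
random signs. The crux is that, for every such combination $f$, the vector
$1-e^{-f}$ is an average over a set system whose VC dimension is at most the
chain length. This rules out the correlation. Random unions, and the VC
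dimension of the union-closure, also play a central role in~\cite{BG}, where
they feed an entropy argument.

\section{Classification of Predicates}

The classification that we generalise is the following.

\begin{theorem}[\cite{BZ}]\label{thm:BZ}
Let $P:D^2\to\{0,1\}$. If some $2\times2$ submatrix of $P$ has exactly one entry
equal to $1$, then $\SP_P(n,\eps)=\Omega(n^2)$. Otherwise $P$ is sparsifiable.
\end{theorem}

\begin{theorem}[\textbf{Main}]\label{thm:main}
There is an absolute constant $C$ such that the following hold for every
$P:D^k\to\{0,1\}$, every $n\geq k$, and every $0<\eps<1$.
\begin{enumerate}
\item $\SP_P(n,\eps)\geq\CL_P(n)$. If $P$ depends on at least two of its
  arguments, then also $\SP_P(n,\eps)=\Omega_k(\min\{\eps^{-2}n,n^2\})$.
\item Every instance $I$ of $\CSP(P)$ has an $\eps$-sparsifier with at most
  $C\eps^{-2}\CL(I)$ constraints.
\end{enumerate}
\end{theorem}

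We begin with the lower bounds. The first is from~\cite{BG}, and the second was
known for cuts~\cite{ACK,CKST}.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(1)]
Consider the instance formed by a chain $\pi_1,\dots,\pi_\ell$, with witnessing
assignments $A_1,\dots,A_\ell$. Give $\pi_j$ weight $\Lambda^j$, where
$\Lambda>8/(1-\eps)$. Then $\Lambda^j\leq\Val(A_j)\leq2\Lambda^j$, so a
sparsifier gives $\pi_j$ weight at most $4\Lambda^j$. If it omitted $\pi_j$, it
would give $A_j$ value at most
$\sum_{i<j}4\Lambda^i\leq8\Lambda^{j-1}<(1-\eps)\Lambda^j$. So it keeps all
$\ell$ constraints.

Now suppose that $P$ depends on its first argument and on another one. View $P$
as a matrix with rows $D$ and columns $D^{k-1}$. There are rows $a_+,a_-$ and
columns $b_+,b_-$ with
\[
 \kappa=P(a_+,b_+)-P(a_+,b_-)-P(a_-,b_+)+P(a_-,b_-)\neq0.
\]
Indeed, otherwise $P$ would be the sum of a non-constant function of the row and
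a non-constant function of the column, and would take at least three values.

Let $t=\max\{1,\min\{\lfloor n/k\rfloor,\lfloor1/(200\eps^2)\rfloor\}\}$. A
\emph{gadget} has $t$ left variables, $t$ right blocks of $k-1$ variables each,
and a constraint of weight $1$ on every pair of a left variable and a right
block. Take $\lfloor n/(kt)\rfloor$ disjoint gadgets. We claim that a sparsifier
keeps more than $t^2/2$ constraints of each. This gives at least $nt/(4k)$
constraints in total, as required.

Since $P$ has a falsifying tuple, we can make all gadgets but one contribute
zero. The claim is then clear for $t=1$, so let $t\geq2$. Let $y_{ij}$ be the new
weight of constraint $(i,j)$ of the remaining gadget, minus $1$. Given
$\alpha,\beta\in\{\pm1\}^t$ and signs $s,s'$, assign $a_{s\alpha_i}$ to left
variable $i$ and $b_{s'\beta_j}$ to right block $j$. Each of these four
assignments has error at most $\eps t^2$. The sum of their errors with
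coefficients $ss'$ is $\kappa\sum_{i,j}y_{ij}\alpha_i\beta_j$. As
$|\kappa|\geq1$, we get $|\sum_{i,j} y_{ij}\alpha_i\beta_j|\leq4\eps t^2$.

Suppose that $k_i$ constraints are omitted in row $i$, and that
$\sum_ik_i\geq t^2/2$. For uniformly random $\beta$, Khintchine's inequality
gives
\[
 \mathbb{E}\max_\alpha\sum_{i,j}y_{ij}\alpha_i\beta_j
 =\sum_i\mathbb{E}\Big|\sum_jy_{ij}\beta_j\Big|
 \geq\sum_i\sqrt{k_i/2}\geq\sum_i\frac{k_i}{\sqrt{2t}}\geq\frac{t^{3/2}}{2\sqrt2}.
\]
Hence $t\geq1/(128\eps^2)$, contrary to the choice of $t$.
\end{proof}

For the upper bound we work with a finite set $E$ and a finite family
$\Phi\subseteq\RR_{\geq0}^E$. For weights $w$ on $E$, put
$w(\varphi)=\sum_iw_i\varphi_i$. An \emph{$\eps$-sparsifier} of $(\Phi,w)$ is a
vector $w'\geq0$ with $w'(\varphi)\in(1\pm\eps)w(\varphi)$ for all
$\varphi\in\Phi$. Its \emph{size} is the size of its support. A CSP instance
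corresponds to $E=\Pi$, with one vector $(P(A(\pi)))_{\pi\in\Pi}$ for each
assignment $A$.

We identify subsets of $E$ with their indicator vectors. For a set system
$\Phi\subseteq\{0,1\}^E$, a \emph{chain} is a sequence $i_1,\dots,i_\ell$ such
that each $i_j$ lies in a member of $\Phi$ containing none of
$i_{j+1},\dots,i_\ell$. A set $S\subseteq E$ is \emph{non-redundant} if each
$i\in S$ lies in a member of $\Phi$ containing no other element of $S$. The
maximum sizes of such a sequence and of such a set are denoted by $\CL(\Phi)$ and
$\NRD(\Phi)$. Neither increases when $\Phi$ is restricted to a subset of $E$.

Theorem~\ref{thm:main}\,(2) is a special case of the following result.

\begin{theorem}\label{thm:sets}
For every $\Phi\subseteq\{0,1\}^E$, all positive weights $w$, and every
$0<\eps<1$, the pair $(\Phi,w)$ has an $\eps$-sparsifier of size
$O(\eps^{-2}\CL(\Phi))$.
\end{theorem}

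The \emph{Rademacher average} of a bounded non-empty set $X\subseteq\RR^E$ is
\[
 \Rad(X)=\mathbb{E}\sup_{x\in X}\sum_{i\in E}\sigma_ix_i,
\]
where $\sigma$ is uniform on $\{\pm1\}^E$. It is unchanged by translating $X$,
negating $X$, or taking the convex hull. The proof uses two published facts
about it. Recall that $H\subseteq\{0,1\}^E$ \emph{shatters} $S$ if its
restriction to $S$ is $\{0,1\}^S$, and that its \emph{VC dimension} is the
largest size of a shattered set.

\begin{theorem}[Dudley~\cite{Dud}; see {\cite[Section~8.3]{Ver}}]\label{thm:vc}
There is an absolute constant $C_0$ such that $\Rad(H)\leq C_0\sqrt{d|E|}$ for
every non-empty $H\subseteq\{0,1\}^E$ of VC dimension at most $d$.
\end{theorem}

\begin{theorem}[Contraction~\cite{Mau}]\label{thm:contr}
Let $x,y,z:T\to\RR^E$ be bounded maps such that
\[
 |x_i(s)-x_i(t)|\leq|y_i(s)-y_i(t)|+|z_i(s)-z_i(t)|
 \qquad\text{for all }i\in E\text{ and }s,t\in T.
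\]
Then $\Rad(x(T))\leq2\Rad(y(T))+2\Rad(z(T))$.
\end{theorem}

Maurer's inequality has the Euclidean norm in the hypothesis and the constant
$\sqrt2$. The form above follows since $|a|+|b|\leq\sqrt{2(a^2+b^2)}$.

\begin{definition}
Let $\cone\Phi$ be the set of non-negative linear combinations of members of
$\Phi$. For positive weights $r$ on $E$, put
\[
 K(r)=\{(r_ig_i)_{i\in E}:g\in\cone\Phi\},\qquad
 \theta(r)=\Rad\big(\{f\wedge1:f\in K(r)\}\big),
\]
where $f\wedge1$ has coordinates $\min\{f_i,1\}$. If $r$ is defined only on
$S\subseteq E$, these refer to the restriction of $\Phi$ to $S$.
\end{definition}

The next proposition is one step of the construction. For
Theorem~\ref{thm:sets} one may think of $r$ as being $w$. The extra freedom is
used in the appendix.

\begin{proposition}\label{prop:step}
Let $\Phi\subseteq\RR_{\geq0}^E$ be finite, let $|E|=m\geq1$, and let
$0<w_i\leq r_i$ for all $i$. There is a vector $w'$ with $0\leq w'\leq2w$ and at
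most $15m/16$ non-zero coordinates such that
\[
 |w'(\varphi)-w(\varphi)|\leq\frac{72\,\theta(r)}{m}\,r(\varphi)
 \qquad\text{for all }\varphi\in\Phi.
\]
\end{proposition}

\begin{proof}
We may delete the zero vector from $\Phi$, and take $w'=0$ if nothing remains.
Otherwise $\theta=\theta(r)$ is positive. Put
\[
 \eta=\frac{9\theta}{m},\qquad\mu=\frac{m}{8\eta},\qquad
 \clip(a)=\max\{-\eta,\min\{\eta,a\}\}.
\]
The function $\clip$ is $1$-Lipschitz. By Theorem~\ref{thm:contr}, the set of
vectors $\clip(f\wedge1-f'\wedge1)$ with $f,f'\in K(r)$ has Rademacher average
at most $4\theta$. So we can fix $\sigma\in\{\pm1\}^E$ with
\begin{equation}\label{eq:sigma}
 \sum_i\sigma_i\clip(f_i\wedge1-f'_i\wedge1)\leq4\theta
 \qquad\text{for all }f,f'\in K(r).
\end{equation}

Let $Y=\conv\{\pm\varphi/r(\varphi):\varphi\in\Phi\}$, and define
\[
 F(x,y)=\sum_ix_i(\sigma_i-\mu w_iy_i)\qquad\text{for }x\in[-1,1]^E,\ y\in Y.
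\]
This function is affine in each argument. By the minimax theorem it has a saddle
point $(x,y)$, that is, $F(x',y)\leq F(x,y)\leq F(x,y')$ for all $x'$ and $y'$.
In particular $F(x,y')\geq F(0,y)=0$, so
$\mu\sum_iw_ix_iy'_i\leq\sum_i\sigma_ix_i\leq m$ for every $y'\in Y$. Taking
$y'=\pm\varphi/r(\varphi)$ gives
\begin{equation}\label{eq:error}
 \Big|\sum_iw_ix_i\varphi_i\Big|\leq\frac m\mu\,r(\varphi)
 =\frac{72\theta}{m}\,r(\varphi).
\end{equation}

We claim that $|x_i|=1$ for at least $m/8$ coordinates. Suppose not. Since $x$
maximises $F(\cdot,y)$, we have $\mu w_iy_i=\sigma_i$ whenever $|x_i|<1$. Write
$y=g-g'$ with $g,g'\in\cone\Phi$ and $r(g)+r(g')\leq1$. Define $f,f'\in K(r)$ by
$f_i=\eta\mu r_ig_i$ and $f'_i=\eta\mu r_ig'_i$. Then
$\sum_i(f_i+f'_i)\leq\eta\mu=m/8$, so at most $m/8$ coordinates have $f_i>1$ or
$f'_i>1$. Hence at least $3m/4$ coordinates satisfy $|x_i|<1$ and
$f_i,f'_i\leq1$. For each of them,
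\[
 \sigma_i(f_i\wedge1-f'_i\wedge1)=\sigma_i\eta\mu r_iy_i=\eta\,r_i/w_i\geq\eta.
\]
These coordinates contribute $\eta$ each to the sum in~\eqref{eq:sigma}, and the
others contribute at least $-\eta$ each. So the sum is at least
$\eta m/2>4\theta$, a contradiction. This proves the claim.

Inequality~\eqref{eq:error} also holds for $-x$. We may therefore assume that
$x_i=-1$ for at least $m/16$ coordinates, and we set $w'_i=(1+x_i)w_i$.
\end{proof}

Call weights \emph{dyadic} if each of them is an integer power of two.

\begin{proposition}\label{prop:iterate}
Let $\Phi\subseteq\RR_{\geq0}^E$ be finite and let $d>0$. Suppose that
$\theta(r)\leq\sqrt{d|S|}$ for every non-empty $S\subseteq E$ and all dyadic
weights $r$ on $S$. Then, for all positive weights $w$ and all $0<\eps<1$, the
pair $(\Phi,w)$ has an $\eps$-sparsifier of size at most $M=10^8\eps^{-2}d$.
\end{proposition}

\begin{proof}
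Start with $w^0=w$, and let $m_t$ be the size of the support of $w^t$. While
$m_t>M$, obtain $w^{t+1}$ by applying Proposition~\ref{prop:step} on the support
of $w^t$, with $r$ equal to $w^t$ rounded up to powers of two. As $r\leq2w^t$,
we have $w^{t+1}(\varphi)\in(1\pm\delta_t)w^t(\varphi)$ for all $\varphi$, where
$\delta_t=144\sqrt{d/m_t}$. If the process takes $T$ steps, then
$m_t\geq(16/15)^{T-1-t}M$ for $t<T$. Therefore
\begin{equation}\label{eq:geom}
 \sum_{t<T}m_t^{-1/2}\leq\frac{M^{-1/2}}{1-\sqrt{15/16}}\leq32M^{-1/2},
\end{equation}
and so $\sum_t\delta_t\leq\eps/2$. It follows that $\prod_t(1-\delta_t)\geq1-\eps$
and $\prod_t(1+\delta_t)\leq e^{\eps/2}\leq1+\eps$.
\end{proof}

It remains to bound $\theta(r)$ for a set system.

\begin{definition}
For $\Phi\subseteq\{0,1\}^E$ and positive weights $r$, let $\HH(r)$ consist of
all unions, including the empty one, of the sets
\[
 \varphi^{\geq t}=\{i\in\varphi:r_i\geq t\},\qquad\varphi\in\Phi,\ t>0.
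\]
\end{definition}

\begin{proposition}\label{prop:union}
Let $\Phi\subseteq\{0,1\}^E$, let $r$ be positive weights, and let $d$ be the VC
dimension of $\HH(r)$.
\begin{enumerate}
\item $d\leq\CL(\Phi)$. If $r$ takes at most $L$ distinct values, then also
  $d\leq L\cdot\NRD(\Phi)$.
\item For every $f\in K(r)$, the vector $(1-e^{-f_i})_{i\in E}$ lies in
  $\conv\HH(r)$.
\item $\theta(r)\leq2eC_0\sqrt{d|E|}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $S$ be shattered by $\HH(r)$, and let $i\in S$. Some member of $\HH(r)$
meets $S$ exactly in $\{i\}$, and hence so does some $\varphi^{\geq t}$. Then
$t\leq r_i$, so $\varphi$ contains $i$ but no other $j\in S$ with $r_j\geq r_i$.
Thus $S$, listed in order of non-decreasing weight, is a chain. Moreover, the
elements of $S$ of any one weight form a non-redundant set.

(2) Write $f_i=r_i\sum_\varphi\lambda_\varphi\varphi_i$ with
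$\lambda_\varphi\geq0$. For each $\varphi$ with $\lambda_\varphi>0$, let
$T_\varphi$ be an independent exponential random variable of rate
$\lambda_\varphi$. The random set $U=\bigcup_\varphi\varphi^{\geq T_\varphi}$
belongs to $\HH(r)$, and
\[
 \Pr[i\notin U]=\prod_{\varphi\ni i}\Pr[T_\varphi>r_i]
 =\prod_{\varphi\ni i}e^{-\lambda_\varphi r_i}=e^{-f_i}.
\]
So the vector in question is the expectation of $U$.

(3) For $a,b\geq0$ we have $|a\wedge1-b\wedge1|\leq e\,|e^{-a}-e^{-b}|$. By~(2)
and Theorem~\ref{thm:contr},
$\theta(r)\leq2e\,\Rad(\conv\HH(r))=2e\,\Rad(\HH(r))$. Now apply
Theorem~\ref{thm:vc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
If $\CL(\Phi)=0$, take $w'=0$. Otherwise, Proposition~\ref{prop:union}, applied
to the restrictions of $\Phi$, verifies the hypothesis of
Proposition~\ref{prop:iterate} with $d=(2eC_0)^2\CL(\Phi)$.
\end{proof}

\section{Conclusion}

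For every predicate and every fixed $\eps$, chain length determines the optimal
size of a sparsifier up to a constant factor. Since Theorem~\ref{thm:sets}
concerns set systems, the upper bound applies equally to instances with several
predicates or several domains.

Three questions remain. First, for $k\geq3$ our criterion is a growth rate
rather than a finite list of forbidden subpredicates, and we do not know how to
decide whether $\CL_P(n)=O(n)$. Second, when $\CL_P(n)$ is superlinear, the
factor $\eps^{-2}$ need not be tight for $P$; for binary conjunction, $n^2$
constraints suffice for every $\eps$. We do not determine the exact dependence
on $\eps$ for each such predicate. Third, the saddle point in
Proposition~\ref{prop:step} solves a linear program with two inequalities for
every assignment, so our proof does not give a polynomial-time algorithm, even
for hypergraph cuts.

\appendix

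\section{Extensions}

\subsection{Systems of Linear Chain Length}\label{sec:examples}

\begin{example}[Binary predicates]
Suppose that no $2\times2$ submatrix of $P:D^2\to\{0,1\}$ has exactly one entry
equal to $1$. The zeros of $P$ then form vertex-disjoint bicliques between rows
and columns~\cite{BZ}. View a constraint $(u,v)$ as an edge from a left copy of
$u$ to a right copy of $v$. An assignment that falsifies all but one edge of a
cycle maps the whole cycle into one biclique, so it falsifies the last edge too.
Hence a chain is a forest, and $\CL_P(n)<2n$. This recovers the upper bound of
Theorem~\ref{thm:BZ}.
\end{example}

\begin{example}[Hypergraph cuts]
Let $\Phi$ be the family of cuts of a hypergraph on $n$ vertices. Insert the
hyperedges of a chain in reverse order. Each crosses a cut that no previously
inserted hyperedge crosses, so it reduces the number of connected components.
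Thus $\CL(\Phi)\leq n-1$, and there is a cut sparsifier with $O(\eps^{-2}n)$
hyperedges, whatever their sizes. This improves the bound $O(\eps^{-2}n\log n)$
of Chen, Khanna, and Nagda~\cite{CKN}.
\end{example}

\begin{example}[Matroids and codes]
Let $\Phi$ consist of the complements of the flats of a matroid of rank $d$,
which are called quotients in~\cite{Qua}. No element of a chain is spanned by
the later ones, so $\CL(\Phi)\leq d$. Hence there are sparsifiers of size
$O(\eps^{-2}d)$. This covers the supports of the codewords of a $d$-dimensional
linear code over any field, with a constant independent of the field.
\end{example}

\begin{example}[Mal'tsev predicates]
If $P^{-1}(0)$ is preserved by a Mal'tsev operation, then
$\CL_P(n)=O(n)$~\cite{LW,BCK}, and so $P$ is sparsifiable. This includes the
case in which $D$ is a finite group, not necessarily Abelian, and $P^{-1}(0)$ is
a coset of a subgroup of $D^k$.
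\end{example}

\subsection{Unweighted Instances}\label{sec:unweighted}

When the weights are equal, chain length can be replaced by the possibly much
smaller non-redundancy $d$, at a cost depending on $m=|E|$~\cite{BG}. Lovett,
Meka, and Wang~\cite{LMW} proved the upper bound
$\eps^{-2}d\log m\cdot\mathrm{poly}(\log(d/\eps),\log\log m)$ and the lower bound
$\Omega(\eps^{-1}d\log(m/d))$. We close the gap. Logarithms are to base two.

\begin{theorem}\label{thm:nrd}
There is an absolute constant $C$ for which the following hold.
\begin{enumerate}
\item Let $0<\eps\leq1/100$, $d\geq C\log(1/\eps)$, and $m\geq\eps^{-2}d$. There
  is a set system on $m$ points with non-redundancy at most $d$ such that, for
  unit weights, every $\eps$-sparsifier has size
  $\Omega(\eps^{-2}d\log(2+\eps^2m/d))$.
\item Let $\Phi$ be a set system on $m$ points with $\NRD(\Phi)=d\geq1$, and let
  all weights $w_i$ lie in $[1,W]$. For every $0<\eps<1$, the pair $(\Phi,w)$ has
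  an $\eps$-sparsifier of size at most $C\eps^{-2}d\log(2+\eps^2Wm/d)$.
\end{enumerate}
\end{theorem}

Some lower bound on $d$ is needed in~(1): a system with $d=1$ is nested, and has
sparsifiers of size $O(\eps^{-1}\log m)$.

\begin{proof}
(1) Let $\ell=\lfloor d/C_1\rfloor$ for a large absolute constant $C_1$. Taking
$C\geq2C_1$ ensures that $\ell\geq\log(1/\eps)$. Put
$q=\lfloor\ell/(40\eps)^2\rfloor$, so that $4\ell\leq q\leq2^{O(\ell)}$. Call
$y\in\RR^q$ \emph{depleted} if at least $q/2$ of its entries equal $-1$. We first
construct $B\subseteq\{0,1\}^q$ with $\NRD(B)\leq d$ such that
\begin{equation}\label{eq:depleted}
 \max_{b\in B}|\langle y,b\rangle|\geq\sqrt{\ell q}/12
 \qquad\text{for every depleted }y.
\end{equation}

Given a depleted $y$, choose $\ell$ disjoint groups of
$g=\lfloor q/(2\ell)\rfloor\geq q/(4\ell)$ coordinates on which $y$ equals $-1$.
Let $\sigma\in\{\pm1\}^q$ be uniform. By the Paley--Zygmund inequality, each
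group contributes at least $\sqrt g/2$ to $\langle y,\sigma\rangle$ with
probability at least $3/32$. The remaining coordinates contribute a non-negative
amount with probability at least $1/2$. So the halfspace
$\{\sigma:\langle y,\sigma\rangle\geq\sqrt{\ell q}/4\}$ has probability at least
$\delta=2^{-4\ell-1}$.

The net theorem~\cite{HW} states that, in a family of VC dimension $v$, a sample
of $O((v/\delta)\log(v/\delta))$ independent points meets all sets of probability
at least $\delta$, with probability at least $1/2$. Halfspaces in $\RR^q$ have VC
dimension $q+1$, so $N=2^{O(\ell)}$ random sign vectors suffice here. Let $B$
consist of the corresponding vectors $b=(\sigma+\mathbf1)/2$, together with
$\mathbf0$ and $\mathbf1$. If the sample meets all the halfspaces,
then~\eqref{eq:depleted} holds, because
$\langle y,\sigma\rangle=2\langle y,b\rangle-\langle y,\mathbf1\rangle$. The
probability that $B$ has a non-redundant set of size
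$s=\lceil\log(Nq)\rceil+1$ is at most $(Nq)^s2^{-s^2}\leq1/4$. As $s=O(\ell)$, we
have $s\leq d$ when $C_1$ is large. So the required $B$ exists.

Let $J$ be the largest integer with $(2^J-1)q\leq m$. Since
$m/q\geq1600\,\eps^2m/d$ and $\eps^2m/d\geq1$, we have $J\geq\log(2+\eps^2m/d)$.
The ground set has levels $0,\dots,J-1$, and level $j$ contains $2^j$ copies of
each of the $q$ coordinates. Leftover points belong to no set. For each $j$ and
each $b\in B$, let $\varphi_{j,b}$ consist of all levels below $j$ together with
the level-$j$ copies of the elements of $b$.

A set containing a point of some level contains all lower levels, so a
non-redundant set lies in a single level. It contains at most one copy of each
coordinate, and if it has at least two points then it is non-redundant for $B$.
Hence the non-redundancy is at most $d$.

Fix an $\eps$-sparsifier and a level $j$. Define $y\in\RR^q$ so that $2^j(1+y_i)$
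is the total new weight of the level-$j$ copies of $i$. Subtracting the errors on
$\varphi_{j,b}$ and $\varphi_{j,\mathbf0}$ gives
$|\langle y,b\rangle|\leq3\eps q<\sqrt{\ell q}/12$ for all $b\in B$. So $y$ is
not depleted, and more than $q/2$ points of level $j$ are kept. The sparsifier
therefore has size at least $Jq/2$.

(2) Put $\Gamma=\log(2+\eps^2Wm/d)$ and $M=C\eps^{-2}d\,\Gamma$. Iterate as in
Proposition~\ref{prop:iterate} while $m_t>M$, but now let $r^t_i$ be
$\max\{w^t_i,w_i\}$ rounded up to a power of two, for $i$ in the support of
$w^t$. Since $w^t\leq2^tw$, the weights $r^t$ lie in $[1,2^{t+1}W]$, and take at
most $t+2+\log W$ values. From $M<m_t\leq(15/16)^tm$ we get $t\leq11\log(m/M)$.
As $M\geq\eps^{-2}d$, the number of values is $O(\Gamma)$.
Propositions~\ref{prop:step} and~\ref{prop:union} now give
\[
 |w^{t+1}(\varphi)-w^t(\varphi)|\leq\delta_t\,r^t(\varphi),
 \qquad\delta_t=O\big(\sqrt{\Gamma d/m_t}\big).
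\]
By~\eqref{eq:geom}, $\sum_t\delta_t\leq\eps/6$ when $C$ is large. We show by
induction that $|w^t(\varphi)-w(\varphi)|\leq\eps w(\varphi)$. If this holds for
all $s\leq t$, then $r^s(\varphi)\leq2(w^s(\varphi)+w(\varphi))\leq6w(\varphi)$
for those $s$. Hence
$|w^{t+1}(\varphi)-w(\varphi)|\leq6\sum_{s\leq t}\delta_s\,w(\varphi)\leq\eps w(\varphi)$.
\end{proof}

\subsection{Valued Predicates}\label{sec:valued}

We now allow predicates $P:D^k\to Q$, where $Q\subset\RR_{\geq0}$ is a finite set
with $0\in Q$ and $|Q|\geq2$. Values and sparsifiers are defined as before.
Khanna, Putterman, and Sudan~\cite{KPS26} characterised the sparsifiability of
such problems up to polylogarithmic factors, in terms of block-diagonal
obstructions whose blocks are shattered. The following triangular variant of
their obstructions, which also allows sums, is exact up to a constant factor.

\begin{definition}
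A \emph{block chain} in $\Phi\subseteq Q^E$ consists of disjoint sets
$S_1,\dots,S_\ell\subseteq E$, and values $a_i<b_i$ in $Q$ for each of their
elements, with the following property. For every $j$ and every
$h\in\prod_{i\in S_j}\{a_i,b_i\}$, there are members of $\Phi$ (possibly none)
that vanish on $S_{j+1}\cup\dots\cup S_\ell$, have pairwise disjoint supports
within $S_j$, and sum to $h$ on $S_j$. The largest value of $\sum_j|S_j|$ is
denoted by $\BCL(\Phi)$.
\end{definition}

A chain in the system of supports of $\Phi$ is a block chain with singleton
blocks. For $Q=\{0,1\}$, taking $h$ to be a unit vector shows that $\BCL=\CL$.

\begin{theorem}\label{thm:valued}
There are $\eps_Q,C_Q>0$, depending only on $Q$, such that the following hold for
every $\Phi\subseteq Q^E$.
\begin{enumerate}
\item If $\eps\leq\eps_Q$, then some restriction of $\Phi$ has positive weights
  for which every $\eps$-sparsifier has size at least $\BCL(\Phi)/2$.
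\item For all positive weights $w$ and all $0<\eps<1$, the pair $(\Phi,w)$ has an
  $\eps$-sparsifier of size at most $C_Q\eps^{-2}\BCL(\Phi)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $\Delta=\max Q$, let $\gamma$ be the least gap between elements of $Q$,
and put $\eps_Q=\gamma/(5\Delta)$. Restrict $\Phi$ to a largest block chain, and
give the elements of $S_j$ weight $\Lambda^j$. Fix a witnessing sum for each $j$
and each pattern $h$. In this part, implied constants may depend on these sums
but not on $\Lambda$ or on the sparsifier.

A sparsifier $w'$ also approximates the weights of sums of members of $\Phi$. The
pattern $h=b$ shows that $w'_i=O(\Lambda^j)$ for $i\in S_j$. Put
$y_i=w'_i/\Lambda^j-1$ for $i\in S_j$. The earlier blocks contribute
$O(\Lambda^{j-1})$ to the weight of a witness for $S_j$, so every pattern $h$ on
$S_j$ satisfies
\[
 \Big|\sum_{i\in S_j}y_ih_i\Big|\leq\eps\Delta|S_j|+O(1/\Lambda).
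\]
Apply this to the pattern that equals $b_i$ exactly when $y_i>0$, and to the
opposite pattern. Subtracting gives
$\sum_{i\in S_j}|y_i|\leq\frac25|S_j|+O(1/\Lambda)$. For large $\Lambda$, at most
half of the elements of $S_j$ can have $y_i=-1$.

(2) Scale $Q$ so that its least positive element is $1$. Put $d=\BCL(\Phi)$; we
may assume that $d\geq1$. Since $\BCL$ does not increase under restriction, by
Proposition~\ref{prop:iterate} it suffices to prove that
$\theta(r)=O_Q(\sqrt{d|E|})$ for dyadic $r$. Let $\HH$ be the system $\HH(r)$
built from the supports of the members of $\Phi$. Its VC dimension is at most
$d$, by Proposition~\ref{prop:union}.

\emph{Step 1: two auxiliary vectors.} For $\lambda\in\RR_{\geq0}^\Phi$, put
\[
 f_i=r_i\sum_\varphi\lambda_\varphi\varphi_i,\qquad
 g_i=r_i\sum_{\varphi:\,\varphi_i>0}\lambda_\varphi,\qquad
 u_i=e^{-g_i},\qquad v_i=f_iu_i.
\]
Note that $g_i\leq f_i$. For any two choices $\lambda,\lambda'$, we claim that
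\begin{equation}\label{eq:lip}
 |f_i\wedge1-f'_i\wedge1|\leq e\,\big(|u_i-u'_i|+|v_i-v'_i|\big).
\end{equation}
We may assume that $f_i\leq f'_i$ and $f_i<1$, so that $u_i\geq1/e$. With
$s=f'_i\wedge1$,
\[
 (s-f_i)u_i=s(u_i-u'_i)+su'_i-v_i\leq|u_i-u'_i|+v'_i-v_i,
\]
which proves~\eqref{eq:lip}. By Proposition~\ref{prop:union}\,(2), the vectors
$\mathbf1-u$ lie in $\conv\HH$. By Theorems~\ref{thm:vc} and~\ref{thm:contr}, it
remains to show that the vectors $v$ have Rademacher average $O_Q(\sqrt{d|E|})$.

\emph{Step 2: $v$ as an average.} A \emph{schedule} is a finite multiset of pairs
$(\varphi,t)$ with $\varphi\in\Phi$ and time $t>0$. Let $N_i(\tau)$ count its
pairs with $t\leq\tau$ and $\varphi_i>0$. Define $h\in Q^E$ as follows. If
$N_i(r_i/2)=0$ and $N_i(r_i)=1$, let $h_i=\varphi_i$ for the unique pair counted.
Otherwise let $h_i=0$. Let $G$ be the set of vectors $h$ arising from schedules.

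Let each $\varphi$ occur at the times of an independent Poisson process of rate
$\lambda_\varphi$ on $(0,\max_ir_i]$. Then
\[
 \mathbb{E}h_i=\sum_\varphi\varphi_i\cdot\frac{\lambda_\varphi r_i}{2}\,e^{-g_i}
 =\frac{v_i}{2}.
\]
Thus $v\in2\conv G$, and it suffices to bound $\Rad(G)$.

\emph{Step 3: the supports of the members of $G$ have VC dimension $O(d)$.} For a
schedule, let $z_i$ indicate that $h_i>0$, let $p_i$ indicate that
$N_i(r_i/2)>0$, and let $q_i=1-2^{-N_i(r_i)}$. Then $p\in\HH$. Also
$q\in\conv\HH$, as one sees by keeping each pair independently with probability
$1/2$. We have $z_i=1$ exactly when $p_i=0$ and $q_i=1/2$. So any two schedules
satisfy $|z_i-z'_i|\leq|p_i-p'_i|+4|q_i-q'_i|$. If the vectors $z$ shatter $S$,
then Theorems~\ref{thm:vc} and~\ref{thm:contr}, applied on $S$, give
$|S|/2\leq10C_0\sqrt{d|S|}$. Hence $|S|=O(d)$.

\emph{Step 4: bounding $\Rad(G)$.} The \emph{Natarajan dimension} of $G$ is the
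largest size of a set $S$ such that the restriction of $G$ to $S$ contains a
product $\prod_{i\in S}\{a_i,b_i\}$ with all $a_i<b_i$. Take such a set. By
Step~3, only $O(d)$ of its elements have $a_i=0$. Group the others into blocks
according to $r_i$, in increasing order.

These blocks form a block chain. Indeed, take a pattern on the block of weight
$\rho$, extend it to $S$, and choose a schedule that realises it. Consider the
pairs with times in $(\rho/2,\rho]$. At each element of this block, exactly one
of them is non-zero, and it has the prescribed value. All of them vanish at every
element $i$ of a later block, because $r_i/2\geq\rho$ and $h_i>0$. So the blocks
have at most $d$ elements in total, and $G$ has Natarajan dimension $O(d)$.

By~\cite{BCHL}, if $G\subseteq Q^E$ has Natarajan dimension $d'$, then for each
$a\in Q$ the system $G_a=\{\{i:h_i=a\}:h\in G\}$ has VC dimension
$O(d'\log|Q|)$. Therefore
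$\Rad(G)\leq\sum_{a\in Q}a\,\Rad(G_a)=O_Q(\sqrt{d|E|})$, by
Theorem~\ref{thm:vc}.
\end{proof}

For binary predicates this gives an explicit extension of Theorem~\ref{thm:BZ}.

\begin{corollary}
Let $P:D^2\to\RR_{\geq0}$, with $D$ finite.
\begin{enumerate}
\item If $P$ or its transpose has a $2\times2$ submatrix in which one row is zero
  and the other row has two different entries, then
  $\SP_P(n,\eps)=\Omega(n^2)$ for all sufficiently small $\eps$.
\item Otherwise $\SP_P(n,\eps)=O_P(\eps^{-2}n)$ for all $0<\eps<1$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By symmetry, assume that the submatrix occurs in $P$. Take the complete
bipartite instance with $\lfloor n/2\rfloor$ variables on each side. Let $S_j$ be
the set of constraints on the $j$th left variable. Assign the non-zero row to
this variable and the zero row to all other left variables, and assign either of
the two columns to each right variable. This realises every pattern on $S_j$ with
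value zero on the other blocks. So $\BCL\geq\lfloor n/2\rfloor^2$, and
Theorem~\ref{thm:valued}\,(1) applies.

(2) Join row $a$ to column $b$ when $P(a,b)=0$, and let $c$ be the number of
components of this bipartite graph. By hypothesis, two rows with a common
neighbour are equal, and so are two such columns. Hence $P(a,b)$ depends only on
the components $[a]$ of the row and $[b]$ of the column, and it is zero exactly
when $[a]=[b]$. Let $e_1,\dots,e_c$ be the standard basis of $Z=\mathbb{Z}_3^c$.
The element $e_{[a]}-e_{[b]}$ determines $P(a,b)$, and it is zero exactly when
$P(a,b)=0$.

Given an instance, let $\mathcal M\leq Z^\Pi$ be the group of all vectors
$(\xi(u)-\zeta(v))_{(u,v)\in\Pi}$ with $\xi,\zeta:V\to Z$. It has at most
$3^{2cn}$ elements. Each assignment $A$ yields the element of $\mathcal M$ with
entries $e_{[A(u)]}-e_{[A(v)]}$.

Let $S_1,\dots,S_\ell$ be a block chain. Let $\mathcal M_j$ be the subgroup of
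vectors that vanish on $S_j\cup\dots\cup S_\ell$, and put
$\mathcal M_{\ell+1}=\mathcal M$. For a pattern $h$ on $S_j$, add up the group
elements of the witnessing assignments. The sum lies in $\mathcal M_{j+1}$. Its
restriction to $S_j$ determines $h$, because the summands have disjoint supports
there. Thus $|\mathcal M_{j+1}/\mathcal M_j|\geq2^{|S_j|}$, and so
$\sum_j|S_j|\leq2cn\log3$. Theorem~\ref{thm:valued}\,(2) completes the proof.
\end{proof}

\end{document}
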